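# The Dehn–Nielsen–Baer theorem for power quotients, with a uniform exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a compact orientable surface of negative Euler characteristic, and let $\Gamma(n)$ be obtained from $\pi_1(S)$ by killing the $n$th powers of simple closed curves. For every integer $n\geq 10^{60}$, we identify $\operatorname{Out}(\Gamma(n))$ with the extended mapping class group modulo $n$th powers of Dehn twists. Coulon, Sisto and Wilton proved this when $S$ is closed and $n$ is a multiple of an integer depending on $S$. In the same range of exponents, we show that $\Gamma(n)$ determines $S$, fits into a Birman exact sequence, and has a two-dimensional classifying space for proper actions.

## 1 Introduction

### 1.1 Main results

Throughout, $S$ is a compact, connected, orientable surface with $\chi(S)<0$, and $\Gamma=\pi_1(S,*)$. Boundary components play the role of punctures: mapping classes may permute them, and isotopies need not fix them pointwise. Let $K(n)\lhd\Gamma$ be generated by the $n$th powers of all simple closed curves, peripheral ones included. The *power quotient* is $\Gamma(n)=\Gamma/K(n)$.

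We write $\mathrm{DT}^n(S)$ for the subgroup of the extended mapping class group $\mathrm{MCG}^\pm(S)$ generated by $n$th powers of Dehn twists. The surface $S_*$ is $S$ punctured at $*$, and its mapping classes are required to fix the new puncture.

Coulon–Sisto–Wilton [CSW, Theorem 1.2] proved a Dehn–Nielsen–Baer theorem for $\Gamma(n)$, for $S$ closed and $n$ divisible by some integer $N(S)$. They ask whether the divisibility can be removed, and whether punctures can be allowed [CSW, §1.2]. Our main theorem answers both questions, with a bound that does not depend on the surface.

**Theorem 1.1.** *For every $S$ and every integer $n\geq10^{60}$, the natural maps*
$$\mathrm{MCG}^\pm(S_*)/\mathrm{DT}^n(S_*)\to\operatorname{Aut}(\Gamma(n))\quad\text{and}\quad \mathrm{MCG}^\pm(S)/\mathrm{DT}^n(S)\to\operatorname{Out}(\Gamma(n))$$
*are isomorphisms.*

For a fixed closed surface, surjectivity for all large $n$ is proved in [CSW], by a limiting argument that gives no bound. We deduce it from a stronger statement.

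**Theorem 1.2.** *Let $n\geq10^{60}$, and let $S'$ be a second surface as above, with fundamental group $\Gamma'$. Every isomorphism $\Gamma(n)\to\Gamma'(n)$ is induced by a homeomorphism $(S,*)\to(S',*)$.*

The proofs rest on the following description of $\Gamma(n)$.

**Theorem 1.3.** *Let $n\geq10^{60}$.*

1. *Every homotopically non-trivial simple closed curve generates a malnormal subgroup of order $n$ in $\Gamma(n)$. Every finite subgroup lies in one of these.*
2. *Attaching one disc for each maximal finite subgroup to the cover $\tilde S/K(n)$ yields a classifying space for proper actions of $\Gamma(n)$.*
3. *The centre of $\Gamma(n)$ is trivial, and the sequence*
$$1\to\Gamma(n)\to \mathrm{MCG}^\pm(S_*)/\mathrm{DT}^n(S_*)\to \mathrm{MCG}^\pm(S)/\mathrm{DT}^n(S)\to1$$
*is exact.*

For closed $S$ and $n$ large in terms of $S$, items (1) and (3) are in [CSW]; the exact sequence goes back to Aramayona–Funar [AF]. Item (2) answers another question from [CSW, §1.2], for the choice of discs made in Section 4.

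The link with mapping class groups is the next result. Here $\angle_\eta(x,y)$ is the distance between the projections of $x$ and $y$ to the annulus around $\eta$.

**Theorem 1.4.** *Let $n\geq10^{60}$. If two non-isotopic simple closed curves $x,y$ generate conjugate subgroups of $\Gamma(n)$, then some curve $\eta$ crossing both satisfies $\angle_\eta(x,y)\geq0.59n$.*

When $y\in \mathrm{DT}^n(S)x$ and $n$ is a suitable multiple, statements of this kind are due to Dahmani [Da] and Dahmani–Hagen–Sisto [DHS]. The injectivity proof in [CSW] depends on those papers and on [BHMS], which accounts for its divisibility hypothesis. We argue in the opposite direction, from $\Gamma(n)$ to $\mathrm{DT}^n(S)$, and use no result from these four papers.

### 1.2 Questions

Some lower bound on $n$ is necessary. For $S$ closed of genus $g$, the group $\Gamma(2)$ is $(\mathbb Z/2)^{2g}$ [CSW], and only its symplectic automorphisms are geometric. However, $10^{60}$ is an artefact of the method, and we do not determine the optimal range. The quotient of $\mathrm{PSL}_2(\mathbb Z)$ by $n$th powers of twists is the $(2,3,n)$ triangle group, which suggests the following.

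**Question 1.5.** Does Theorem 1.1 hold for every $n\geq7$?

### 1.3 Outline of the paper

Section 2 collects facts about simple geodesics. Section 3 imposes the relations of $\Gamma(n)$ one at a time. Its planar counting argument, Lemma 3.2, adapts Ol'shanskii's method of contiguity subdiagrams and weights [Ol, Chapter 5].

The main new ingredient is that the relators are kept *simple*. A simple curve twists by the same signed amount at all its crossings with another curve. We use this to show that two of its lifts which fellow-travel in a quotient already do so in the hyperbolic plane, apart from one controlled exception.

Section 4 proves Theorems 1.3 and 1.4, and Section 5 computes the kernels in Theorem 1.1. Section 6 recognises subsurfaces from the orders of certain elements, and proves Theorem 1.2 by cutting along curves.

## 2 Hyperbolic geometry

From now on, $n\geq10^{60}$. A *curve* is the isotopy class of a homotopically non-trivial simple closed curve, possibly peripheral. Two curves *cross* if their intersection number is positive. The twist $T_\gamma^n$ inserts $\gamma^{\pm n}$ at each crossing with $\gamma$, so it acts trivially on $\Gamma/\langle\!\langle\gamma^n\rangle\!\rangle$.

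### 2.1 Runs

A hyperbolic metric on $S$ with geodesic boundary is *admissible* if every closed geodesic has length at least $1$. By the collar lemma, we get one by giving length $1$ to the boundary components and to the curves of any pants decomposition. In the resulting pairs of pants, the simple orthogeodesics have length less than $5$.

Fix an admissible metric, with universal cover $\tilde S\subset\mathbb H^2$ and distance $d$. Curves are realised as geodesics. Geodesics in Fermi coordinates $(t,h)$ about a line satisfy $\tanh h=ae^t+be^{-t}$, which gives:

$$\text{a segment whose projection to a line contains }[t-1,t+1]\text{ passes over }t\text{ at height}<1.\tag{2.1}$$

An *axis* $A$ is the axis of a non-trivial element of $\Gamma$. Its *period* $|A|$ is the translation length of a generator of its stabiliser. The *run* of a line $\ell$ along $A$ is the set of points of $\ell$ within distance $1$ of $A$. We measure it in periods of $A$.

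In the upper half-plane with $A$ the imaginary axis, a line with endpoints $x<0<y$ has *twist* $\log(y/|x|)/|A|$. Two oriented lines with twists of the same sign cross $A$ in the same direction if and only if they run along $A$ in the same direction.

**Lemma 2.1.**

1. *A segment within distance $2$ of two distinct axes $A,A'$ has length at most $|A|+|A'|+100$.*
2. *Let $A\neq\ell$ be lifts of curves $\gamma,\lambda$. If they do not cross, the run of $\ell$ along $A$ has at most $3$ periods. If they cross, the run is centred at the crossing point, and its number of periods is within $2$ of the absolute value of the twist. Up to an error of $1$, the twist depends only on $\gamma$ and $\lambda$; we denote it by $\operatorname{tw}_\gamma(\lambda)$.*
3. *Suppose that $A'$ crosses $A$ at $o$, that $|A'|\leq|A|$, and that the run of $\ell$ along $A$ extends $1000$ periods on both sides of $o$. Then $\ell$ crosses $A'$ in that part of the run. If a lift of a curve has a run of $10^4$ periods along $A$, then $A$ is a lift of a curve.*
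4. *If $|\operatorname{tw}_\gamma(\lambda)|\geq0.505n$, then $T_\gamma^{\pm n}\lambda$ is shorter than $\lambda$, for a sign depending only on the sign of the twist.*

*Proof.* (1) Along the middle of a longer segment, the axes are $e^{-40}$-close over a length $|A|+|A'|$. The commutator of their generators then moves a point by less than $1$. So it is trivial, and $A=A'$.

(2) Hyperbolic trigonometry shows that the run and the projection of $\ell$ to $A$ have the same length up to $2$. The bounds follow because the translates of lifts of $\lambda$ under $z\mapsto e^{|A|}z$ do not cross each other.

(3) Take segments of $A$ and $A'$ centred at $o$, of radius $500|A|$. By (1), the endpoints of each are more than $2$ from the other axis. So the segments still cross after their endpoints are moved by at most $1$. This proves the first claim. If $A'$ were a translate of $A$, it would also give two crossing lifts of the curve, which proves the second.

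(4) By (1) and (2), the middle $0.501n$ periods of the runs at the various crossings are disjoint. The appropriate twist inserts $\gamma^n$ against the direction of each run. Each of these middle portions can then be replaced by a path of length at most $0.499n|A|+4$. ∎

### 2.2 Annular projections

For $x,y$ crossing $\eta$, let $\angle_\eta(x,y)$ be the diameter of their projection to the annular curve graph of $\eta$ [MM, §2.4]. It is invariant under homeomorphisms and satisfies the triangle inequality. Counting crossings in the annular cover shows that it is within $10$ of $|\operatorname{tw}_\eta(x)-\operatorname{tw}_\eta(y)|$, in any metric. An upper bound on $\angle_\eta$ is understood to apply whenever the quantity is defined.

We use the following standard facts, with $\theta=1000$.

- **(A1)** If $x,y$ do not cross, or both have length at most $20$, then $\angle_\eta(x,y)\leq\theta$. If $x$ has length at most $20$, then $\angle_\eta(x,y)$ is within $\theta$ of $|\operatorname{tw}_\eta(y)|$.
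- **(A2)** (Behrstock [Be].) If $x,a,b$ pairwise cross, then $\min\{\angle_a(x,b),\angle_b(x,a)\}\leq\theta$.
- **(A3)** Up to an error of $\theta$, the map $T_c^k$ shifts $\operatorname{tw}_c$ by $k$ (with a suitable sign convention), and preserves $\operatorname{tw}_\eta$ for $\eta\neq c$ disjoint from $c$.

The constant is independent of $S$. Indeed, (A1) follows from Lemma 2.1(1),(2), and so does (A2) once $x$ is given length $1$. For (A3), use a lift of $T_c^k$ fixing a complementary region, together with Lemma 2.1(2).

## 3 Approximations of $\Gamma(n)$

### 3.1 Graded sequences

Fix an admissible metric and oriented curves $\beta_1,\dots,\beta_m$. For $0\leq j\leq m$, put
$$K_j=\langle\!\langle\beta_1^n,\dots,\beta_j^n\rangle\!\rangle,\qquad d_j(x,y)=\min_{k\in K_j}d(x,ky).$$
Let $\tau_j$ denote stable translation length for the pseudo-metric $d_j$, and let $\mathcal T_j$ be the set of curves whose $n$th power lies in $K_j$.

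A curve is *$j$-reduced* if none of its lifts has a run of more than $0.6n$ periods along a lift of a curve in $\mathcal T_j$. In particular, it is not in $\mathcal T_j$. The sequence is *graded* if each $\beta_j$ is $(j-1)$-reduced and the numbers $r_j=\tau_{j-1}(\beta_j)$ are non-decreasing. Then $r_j\geq r_1\geq1$. Set
$$\varepsilon=10^{-24},\quad\kappa=10^{-7},\quad\Lambda=10^{26},\quad L_j=nr_j,\quad e_j=10^{30}r_j\leq10^{-6}\varepsilon L_j.$$

Segments $p=[p_-,p_+]$ are oriented, and subsegments inherit the orientation. We write $|p|_j=d_j(p_-,p_+)$, and call $p$ a *$j$-geodesic* if this equals its length. A *$j$-line* is an oriented lift of $\beta_j$.

A segment $p$ is a *$j$-contact* with a $j$-line $\ell$ if there are $z_\pm\in\ell$ with $d_{j-1}(p_\pm,z_\pm)\leq\Lambda r_j$. Its *size* is $|p|_{j-1}$, and its *direction* is that of $[z_-,z_+]$. A segment is *tame in rank $j$* if it contains no $j$-contact of size greater than $0.61L_j$.

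Consider segments $p,q$, with *gaps* $\delta_\pm=d_m(p_\pm,q_\pm)$.

- The pair is *short* if $|p|_m\leq100(\delta_-+\delta_+)+30$.
- The pair is *flat* if there are $p'\subset p$, $q'\subset q$ and $k\in K_m$ with $d(p'_\pm,kq'_\pm)\leq1$ and $d_m(p_\pm,p'_\pm)\leq100\delta_\pm+10$.
- A *$j$-bead* between $p$ and $q$ is a pair of $j$-contacts $x\subset p$, $y\subset q$ of size at least $0.37L_j$, in opposite directions, with lines in the same $K_j$-orbit, such that $d_j(x_\pm,y_\pm)\leq0.011L_j$.

Thus a bead is a place where $p$ and $q$ go around a relator on opposite sides.

**Proposition 3.1.** *Let $(\beta_1,\dots,\beta_m)$ be graded. Let $\lambda$ be an $m$-reduced curve, let $\tau=\tau_m(\lambda)$, and let $p,q$ be segments on lifts of $\lambda$.*

- **(R1)** *For $j\leq m$, the segment $p$ is tame in rank $j$, and any $j$-contact in $p$ of size at least $\varepsilon L_j$ has size at most $50\tau$.*
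- **(R2)** *The $d_m$-diameter of $p$ is at most $2|p|_m$.*
- **(R3)** *If $p$ spans $t$ periods, then $\bigl||p|_m-t\tau\bigr|\leq10^6\tau$. If $t\leq1$, then $|p|_m\leq12\tau$.*
- **(R4)** *Either $(p,q)$ is short or flat, or for some $j\leq m$ there is a $j$-bead $(x,y)$ between $p$ and a $K_m$-translate of $q$ with $d_m(p_\pm,x_\pm)\leq100\delta_\pm+1000\kappa L_j$.*
- **(R5)** *If $\delta_\pm\leq D$ and $|p|_m>200D+10^4\tau$, then for some $k\in K_m$ the segments $p$ and $kq$ lie on the same lift of $\lambda$ and point in the same direction.*

The rest of this section proves the proposition, together with the lemmas below, by induction on $m\geq0$. We treat all admissible metrics at once. For $m=0$ there are no contacts or beads, and the same proofs apply.

By induction, the proposition holds for $\beta_j$ and $d_{j-1}$ whenever $j\leq m$. In particular, by (R3),

$$\text{the }e_j\text{-neighbourhood of a }j\text{-line has diameter at most }0.51L_j\text{ for }d_j.\tag{3.1}$$

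So a $j$-contact in an $m$-geodesic has size at most $0.51L_j$.

### 3.2 A Greendlinger lemma

A *diagram* for $w\in K_j$ is a map from a compact planar surface $P$ to $S$ of the following kind. One boundary component, the *outer* one, maps to the closed geodesic of $w$; it is omitted if $w=1$. Each other component, called a *cell*, maps to a closed geodesic $\beta_i^{nt}$ with $i\leq j$ and $t\neq0$. We call $i$ its *rank*.

An arc between boundary components determines a pair of axes, by lifting. The diagram is *reduced* if no embedded arc between distinct cells of the same rank $i$ gives two lines in the same $K_{i-1}$-orbit. If such an arc exists, the loop around the arc and the two cells reads
$$\alpha^{ns}k\alpha^{nt}k^{-1}=\alpha^{n(s+t)}\cdot(\alpha^{-nt}k\alpha^{nt})\cdot k^{-1},\qquad k\in K_{i-1},\tag{3.2}$$
with $\alpha$ conjugate to $\beta_i$. So we can replace the two cells by at most one of rank $i$, and some of lower rank. This process terminates, by lexicographic induction on the numbers of cells, starting from the top rank.

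**Lemma 3.2.** *Let $1\leq j\leq m$.*

1. *A reduced diagram for $1\in K_j$ has no cells.*
2. *Let $w\in K_j\setminus K_{j-1}$. Consider a broken geodesic from a point $o$ to $wo$, made of at most four segments, each tame in ranks less than $j$. Then there are $j$-contacts $s_1,\dots,s_l$, lying in this order on distinct segments, all in the same direction and with lines in one $K_j$-orbit, such that*
$$\sum_i|s_i|_{j-1}\geq(1-\kappa)L_j\quad\text{and}\quad\sum_{i\in\mathbb Z/l}d_j\bigl((s_i)_+,(s_{i+1})_-\bigr)\leq\kappa L_j.$$

*Proof.* Take a reduced diagram. In (1), we suppose that it has cells and let $j$ be their top rank. In (2), the top rank is $j$.

In case (2), extend the broken geodesic $w$-periodically. Send each point of the axis of $w$ to the first point of this path that projects to it. This cuts the outer boundary into at most four arcs, called *sides*, one for each segment that is hit. By (2.1), a side of length at least $2$ admits a monotone map to its segment moving points by at most $2$. We give sides rank $\infty$.

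*Step 1: nets.* A *net* consists of a set of cells, called *vertices*, and a family of rectangles in $P$ with disjoint interiors, called *edges*. Vertices and sides are *nodes*. Each end of an edge is an interval, possibly a point, in a node. Lifting an edge gives two segments $I,J$, which we orient in parallel.

Each edge is labelled *minor* or *major*. The ends of a minor edge have length at most $2$. If the lower rank of the two nodes of a major edge is $i<\infty$, we require
$$d_{i-1}(I_\pm,J_\pm)\leq\Lambda r_i/2.\tag{3.3}$$
We view the net as a graph in the sphere obtained by capping off $P$. We require every face, except the one containing the outer cap, to have at least three edges. A vertex is *covered* if it is a union of ends of edges.

There is a net in which every cell is a covered vertex. If $P$ has at most two boundary components, then $w$ is conjugate to a power of $\beta_j$, and we take $P$ itself, cut into rectangles.

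Otherwise, choose two cells as poles. Triangulate $P$ ideally by joining every other boundary component to both poles, and adding arcs from pole to pole. An arc between cells joins distinct axes, since the diagram is reduced. For the same reason, at most one of the two arcs at the outer boundary joins equal axes. So we can choose an endpoint of the axis of each boundary component in such a way that each lifted triangle gets three distinct ideal points. Spinning and straightening the triangles gives a pleated surface [Th, Chapter 8]. That is, $P$ acquires a hyperbolic metric with geodesic boundary for which the map, after a homotopy, is $1$-Lipschitz and preserves length on $\partial P$.

Take the rectangles dual to the edges of the cut locus of $\partial P$. The two ends of each are exchanged by a reflection. By (2.1), either they have length at most $2$, or corresponding points are within distance $4$. Finally, cut the rectangles lengthwise at the endpoints of the sides. This is the required net.

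*Step 2: long edges.* An edge is *long at* a vertex $U$ if its end in $U$ spans at least $2\varepsilon n$ periods. Let $U$ have rank $i$, and let the other node have rank $i'$. We claim that
$$i'>i,\quad\text{and}\quad \varepsilon L_i\leq50r_{i'}\ \text{ if }i'<\infty.\tag{3.4}$$

If $i'<i$, the end in $U$ is an $i'$-contact that violates (R1). If $i'=i$, then (R5) makes the two lines coincide modulo $K_{i-1}$, with $I$ and $J$ in the same direction. For distinct cells, this contradicts reducedness. For a single cell, $I$ and $J$ have opposite boundary orientations, so an element of $\Gamma$ would reverse an axis. Hence $i'>i$, and (R1) gives the inequality.

Moreover, if $i<j$, tameness of the other node shows that the end in $U$ spans at most $0.62n$ periods.

*Step 3: removing strips.* Let $U,V$ be nodes, possibly equal, and let $i$ be the least of their ranks and $j$. A *bond* is a vertex $\Pi$ of rank less than $i$, together with two edges long at $\Pi$ that join it to $U$ and $V$. A *strip of level $i$* is a disc, all of whose interior vertices have rank less than $i$, bounded by an arc of $U$, an arc of $V$, and either

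- two major edges, or
- two bonds, with a third bond lying between them.

To *remove* a strip of the first kind, replace it and its two bounding edges by one major edge. For the second kind, keep the two bounding bonds and replace everything between them by one major edge, whose ends are the whole arcs of $U$ and $V$ between the bonds. The new rectangle passes on one side of all the cells in the strip, and these cease to be vertices. The number of edges decreases, and the only new faces are triangles.

At stage $i=1,\dots,j$, remove strips of level $i$ until none is left. All cells deleted so far have rank less than $i$, so the strip lifts to $\tilde S/K_{i-1}$. This gives (3.3) for the new edge in the first case. In the second case, (3.1) and (3.4) show that the gap across a bond of rank $i''$ is at most $L_{i''}\leq50r_i/\varepsilon=\Lambda r_i/2$. No condition is needed between two sides.

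From now on we work in the final net. Every cell of rank $j$ is still a vertex. A vertex can become uncovered only by serving as a bond. So any uncovered vertex has rank less than $j$ and at least two long edges.

*Step 4: choice of a region.* A *bay* at a node $V$ is a disc whose interior vertices have rank less than that of $V$, and which has one of two forms:

- it is bounded by an arc of $V$ and a major edge from $V$ to itself;
- it is bounded by arcs of $V$ and of a vertex $U$, and two edges from $U$ to $V$ long at $U$, and it has an interior vertex of rank at least that of $U$.

A bay of the first form also has an interior vertex, by the condition on faces.

Every strip in the final net contains a bay. Indeed, its level $i$ is less than $j$, and the edges defining it were present at the end of stage $i$. It was not a strip then, so it contained a vertex of rank at least $i$. Deleting that vertex created a major edge in the disc whose nodes both have rank greater than $i$. Later removals always leave such an edge. In the final net, it must be a loop at the higher of the two nodes of the strip, and so it bounds a bay.

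If there is a bay, let $E$ be an innermost one. Otherwise, let $E$ be the whole diagram with its cells filled in. Call the vertices interior to $E$ *inner*, and call the at most four arcs of nodes on $\partial E$ *walls*. Let $h$ be the top rank of an inner vertex.

Fix $i\leq h$. Call an inner vertex or a wall *big* if its rank is at least $i$, and let $N$ be the number of big inner vertices. Then:

- **(a)** at most $3(N+5)$ major edges in $E$ join big nodes;
- **(b)** at most $6(N+5)$ inner vertices of rank less than $i$ have two long edges to big nodes.

To see this, mark the big nodes and, if there are walls, a point outside $E$. In each case we have disjoint arcs on a sphere with at most $N+5$ marked points. An inessential arc would give a smaller bay or a strip. Two parallel arcs in (a), or three in (b), would give a strip. Finally, there are at most $3(N+5)$ parallel classes of disjoint essential arcs.

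*Step 5: weights.* Give a vertex of rank $i$ the weight $\omega=\sqrt{r_i}$. Let $N(s)$ count the inner vertices of weight at least $s$, so their total weight is $W=\int_0^\infty N(s)\,ds$. Let $N_h\geq1$ be the number of rank $h$.

Call an inner vertex *special* if it has rank less than $h$ and at least two long edges. By (3.4), a long edge at a vertex of weight at least $s$ leads to a side or to a vertex of weight at least $24s$. By (b), at most $6N(24s)+36N_h$ special vertices have weight in $[s,2s)$. So the special vertices have total weight at most
$$2\int_0^{\sqrt{r_h}}\bigl(6N(24s)+36N_h\bigr)\,ds\leq W/2+72N_h\sqrt{r_h}.$$
Hence the non-special inner vertices have total weight at least $W/146$.

For an inner vertex $U$ of rank $i$, let $\phi(U)=\sum|I|_{i-1}/L_i$, summed over the ends $I$ in $U$ that are not long. We bound $\sum_U\phi(U)\omega(U)$.

Suppose that such an end belongs to a major edge whose lower node has rank $i'\leq i$. Then $|I|_{i-1}\leq3\varepsilon L_i$ by (R3). Also $|I|_{i-1}\leq L_{i'}$, by tameness when $i'<i$. So this end contributes at most
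$$\min\{3\varepsilon,\,r_{i'}/r_i\}\sqrt{r_i}\leq\sqrt{3\varepsilon}\,\sqrt{r_{i'}}.$$
By (a), the sum of $\sqrt{r_{i'}}$ over the relevant major edges is at most $\int_0^{\sqrt{r_h}}3(N(s)+5)\,ds\leq18W$. By Euler's formula there are at most $15W$ minor edges in $E$, and each contributes at most $4/n$. Therefore
$$\sum_U\phi(U)\omega(U)\leq63\sqrt\varepsilon\,W,$$
and some non-special vertex $Z$ has $\phi(Z)<10^{-8}$.

A vertex of rank less than $j$ with at most one long edge is covered, so it has $\phi\geq0.37$ by Step 2 and (R3). Thus $Z$ has rank $h$, and its long edges end on walls of higher rank. At most one ends on each wall, since two would bound a strip or a smaller bay. If $h<j$, then $E$ is a bay and there is only one such wall, which is impossible. So $Z$ has rank $j$, it is covered, and its long edges end on distinct sides.

Since $\phi(Z)<10^{-8}$, at least one long edge exists. This is a contradiction in case (1). In case (2), move the far ends of the long edges onto the broken geodesic to obtain the $s_i$. Their order and direction come from planarity. The inequalities follow from $\phi(Z)<10^{-8}$ and the triangle inequality, since the diagram lifts to $\tilde S/K_j$. ∎

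Apply the lemma to a single $(i-1)$-geodesic, for $j\leq i\leq m$. We obtain
$$d_{j-1}(x,kx)\geq0.99L_j\qquad\text{for all }x\in\tilde S,\ k\in K_m\setminus K_{j-1},\tag{3.5}$$
and hence
$$|p|_m\geq\min\{|p|_{j-1},\ 0.99L_j-|p|_{j-1}\}\qquad\text{for every segment }p.\tag{3.6}$$

### 3.3 From contacts to runs

The next lemma says that a contact on a simple geodesic is visible in $\mathbb H^2$.

**Lemma 3.3.** *Let $j\leq m$ and let $\lambda$ be $(j-1)$-reduced. Let $p$ be a segment on a lift of $\lambda$ which is a $j$-contact, of size at least $\varepsilon L_j$, with a line $\ell$ whose generator is $\alpha$. Then there is an oriented lift $A$ of a curve, with generator $g\in\alpha K_{j-1}$, such that:*

1. *some subsegment $\bar p\subset p$ with $d_{j-1}(\bar p_\pm,p_\pm)\leq e_j$ lies within distance $1$ of $A$, and runs along $A$ in the direction of the contact;*
2. *for suitable parametrisations by periods, $d_{j-1}(A(t),\ell(t))\leq e_j/4$ for all $t$.*

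*If two contacts with $\ell$ on lifts of $\lambda$ have size at least $0.3L_j$, their axes are in the same $K_{j-1}$-orbit.*

We call $A$ the *axis of the contact*. By (2) and (R3), a segment $s$ of $t$ periods within distance $2$ of $A$ has $\bigl||s|_{j-1}-tr_j\bigr|\leq e_j$. So Lemma 2.1(1) gives the following, for translates of axes of contacts of rank at most $j$:

$$\text{a segment within distance 2 of two distinct such axes has }d_{j-1}\text{-diameter}\leq3e_j.\tag{3.7}$$

*Proof.* Apply (R4) for $d_{j-1}$ to $(p,\alpha p)$. The gaps are at most $D=3\Lambda r_j$, so the pair is not short.

Suppose that we get an $i$-bead $(x,y)$, with $i<j$. By tameness, $L_i\geq\varepsilon L_j$, so $101D\leq\kappa L_i$. Let $g_0$ generate the axis of $x$, which exists by induction. The points $z_\pm\in\ell$ near $p_\pm$ are within $1002\kappa L_i$ of that axis for $d_{j-1}$, so $g_0$ moves them by at most $10^{-3}L_i$. They are at least $0.36L_i$ apart, by (3.6). Now (R5) for $\beta_j$ gives $g_0\in K_{j-1}\langle\alpha\rangle$. But modulo $K_{j-1}$, the element $\alpha$ has infinite order, while $g_0$ has finite order and is non-trivial by (3.5). This is a contradiction.

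So the pair is flat. There are $g\in\alpha K_{j-1}$ and $p',p''\subset p$ with $d(p'_\pm,gp''_\pm)\leq1$, whose endpoints are within $103D$ of $p_\pm$ for $d_{j-1}$. Put $\Delta=d(p'_-,p''_-)$. By convexity, $|d(z,gz)-\Delta|\leq3$ for all $z\in p''$.

Let $h(z)$ be the distance from $z$ to the axis $A$ of $g$, and let $\|g\|\geq1$ be the translation length of $g$. Then
$$\|g\|+2h(z)-3\leq d(z,gz)\leq\|g\|+2h(z),$$
so $h$ varies by at most $5$ on $p''$. Along a geodesic, $\sinh h$ (taken with a sign) solves $f''=f$. It follows that $h\leq1$ on the segment $\bar p$ obtained by deleting length $10$ from each end of $p''$.

By (R2), the segment between $p'_-$ and $p''_-$ has $d_{j-1}$-diameter at most $412D$. So it omits almost all of $p'$ and $p''$, as measured by $d_{j-1}$, and hence $\bar p$ is longer than $\Delta+3\geq\|g\|$. Since $g$ moves $\bar p_-$ by at most $211D$ for $d_{j-1}$, property (R2) puts the initial segment of $\bar p$ of length $\|g\|$ within $530D$ of $z_-$. Translating by powers of $g$ gives (2), and the direction in (1).

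Any root of $g$ commutes with $\alpha$ modulo $K_{j-1}$, so it lies in $K_{j-1}\langle\alpha\rangle$ by (R5). Hence $g$ is not a proper power. Since $\bar p$ spans at least $\varepsilon n/2$ periods, Lemma 2.1(3) shows that $A$ is a lift of a curve.

For the last assertion, let $A,A'$ be the two axes. Take a positively oriented segment of $0.2n$ periods in each run. After translating one along its axis, the gaps for $d_{j-1}$ are at most $e_j$. Apply (R4). The pair is not short. A bead would give an axis of lower rank, hence distinct from $A$, that violates (3.7). So the pair is flat, and (3.7) gives $A=kA'$ with $k\in K_{j-1}$. ∎

The curve covered by $A$ belongs to $\mathcal T_j$. So lifts of an $m$-reduced curve are tame in all ranks up to $m$, which is the first part of (R1).

### 3.4 Quadrilaterals

A *trimming* of $(p,q)$ is a pair of subsegments $(p',q')$ whose gaps $\delta'_\pm$ satisfy
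$$d_m(p_\pm,p'_\pm)+100\delta'_\pm\leq100\delta_\pm.$$

**Lemma 3.4.** *Let $p,q$ be tame in ranks up to $m$, and suppose that the pair is neither short nor flat. After translating $q$ by an element of $K_m$, there are $j\leq m$, a trimming with $d_j(p'_\pm,q'_\pm)=\delta'_\pm$, and a $j$-bead $(x,y)$ between $p'$ and $q'$ such that, for each sign,*
$$d_j(x_\pm,y_\pm)\leq\kappa L_j\quad\text{or}\quad d_j(x_\pm,p'_\pm)\leq\delta'_\pm+\kappa L_j.$$

*Proof.* By compactness, choose a trimming minimising $\delta'_-+\delta'_+$. After translating $q$, form a broken geodesic $u,p',v,(wq')^{-1}$ from $q'_-$ to $wq'_-$. Here $w\in K_m$, and $u,v$ are $m$-geodesics of lengths $\delta'_-,\delta'_+$.

If $w=1$, deleting length $\delta'_\pm+10$ from the ends of $p'$ leaves a segment that follows $q'$ within distance $1$. The pair is then short or flat. So $w\in K_j\setminus K_{j-1}$ for some $j$, and Lemma 3.2 applies. Let $c$ be the total size of the resulting contacts on $u$ and $v$.

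If $c<0.01L_j$, tameness forces contacts of size at least $0.37L_j$ on both $p'$ and $q'$. They form the required bead.

Suppose that $c\geq0.01L_j$. If $u$ and $v$ both carry contacts, then (3.1) gives $|p'|_m\leq52(\delta'_-+\delta'_+)$, so the pair is short. Say, then, that only $u$ does, and let $t$ be the length of $u$ after its contact.

At least one of $p',q'$ carries a contact. Move the start of each one that does to the end of its contact. The gap $\delta'_-$ drops by at least $c-\kappa L_j>0$. If $p'_-$ moves, it moves by at most $t+0.51L_j$, and the gap drops by at least $t+c-\kappa L_j$. So we get a trimming with smaller gaps, a contradiction. ∎

*Proof of (R1)–(R3).* Write $|\lambda|$ for the length of $\lambda$. By Lemma 2.1(1), any segment $\bar s$ supplied by Lemma 3.3 on a lift of $\lambda$ has length at most $2|\lambda|$.

We show by induction on length that $p$ can be cut into pieces of length at most $2|\lambda|$ whose $d_m$-diameters sum to at most $2|p|_m$. This is clear if $p$ is an $m$-geodesic. Otherwise, follow $p$ by an $m$-geodesic back to a translate of $p_-$, and apply Lemma 3.2. We get a $j$-contact $s\subset p$ of size at least $0.48L_j$, and one of size at least $0.38L_j$ on the $m$-geodesic. Writing $p=p_1\bar sp_2$, we have
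$$|p_1|_m+|p_2|_m\leq|p|_m-0.37L_j,$$
while $\bar s$ has diameter at most $0.51L_j$. This completes the induction and proves (R2).

Let $D$ be the largest $d_m$-diameter of a segment of one period. Cut a segment of $6k$ periods into $k$ equal blocks. The pieces meeting the middle third of a block lie in that block, and their diameters sum to at least $D$. Letting $k\to\infty$ gives $D\leq12\tau$. In particular, $\tau\geq1/24$.

A $j$-contact $s$ of size at least $\varepsilon L_j$ has $|s|_m\leq2D+2e_j$. By tameness and (3.6), $|s|_m\geq0.6|s|_{j-1}$. This completes (R1).

Put $R=200\tau$. Suppose that $q$ is an $m$-geodesic and the gaps of $(p,q)$ are at most $R$. We claim that $p$ lies within $500R$ of $q$ for $d_m$. Apply Lemma 3.4. Property (R2) deals with the short case, the flat case and the trimmed ends. A $j$-bead has $L_j\leq R$ by (R1), so (R2) deals with its contact too. The pairs before and after the bead have gaps at most $R$, so the claim follows by induction on length.

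Consequently $d_m(p_-,z)+d_m(z,p_+)\leq|p|_m+2\cdot10^5\tau$ for all $z\in p$. Fix $x$ on the axis of $\lambda$ and put $f(k)=d_m(x,\lambda^kx)$. Then $f$ is subadditive and $f-2\cdot10^5\tau$ is superadditive. So $k\tau\leq f(k)\leq(k+2\cdot10^5)\tau$, and (R3) follows. ∎

### 3.5 Changing the metric

**Lemma 3.5.**

1. *Every curve outside $\mathcal T_m$ is conjugate modulo $K_m$ to an $m$-reduced curve. Only finitely many of these conjugacy classes have $\tau_m$ below a given bound.*
2. *If $m\geq1$ and $\lambda$ is $m$-reduced, then $\tau_m(\lambda)\geq r_m$ or $\tau_m(\lambda)=\tau_{m-1}(\lambda)$.*
3. *For any other admissible metric, $K_m$ arises from a graded sequence of length at most $m$.*

*Proof.* (1) A shortest curve in the class is $m$-reduced, by Lemma 2.1(4). By (R3), the class contains an element of $\Gamma$ with translation length at most $12\tau_m$.

(2) If $|p|_m<|p|_{m-1}$ for a segment on a lift of $\lambda$, then Lemma 3.2 gives an $m$-contact in $p$ of size at least $0.48L_m$. Now apply (R1).

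(3) Consider the shortest lists of curves whose $n$th powers normally generate $K_m$. Working in the new metric, use (1) to choose such a list that minimises $r_1$, then $r_2$, and so on, with the $j$th term $(j-1)$-reduced. If $r_{j+1}<r_j$, then by (2) we could lower $r_j$ by exchanging two terms. So each initial part of the list is graded, and the construction can continue. ∎

Given a curve $\gamma$, call the components of the complement of its lifts *regions*. Algebraic intersection with $\gamma$ assigns an integer *height* to each region. Adjacent regions have heights differing by one, and $K(n)$ preserves heights modulo $n$.

**Lemma 3.6.** *Let $A$ be a lift of a curve $\gamma\notin\mathcal T_m$. Let $\ell_1,\ell_2$ be oriented lifts of one curve, crossing $A$ in opposite directions. Let $A_i$ be either $A$ or the next lift of $\gamma$ crossed by $\ell_i$, and suppose that $A_1,A_2$ are not both $A$. Then $A_1\notin K_mA_2$.*

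*Proof.* Suppose that $A_1=kA_2$ with $k\in K_m$. Then $k\neq1$. Comparing heights, $A_1$, $A$ and $A_2$ all separate the same pair of heights. So, if $A_i\neq A$, the segment of $\ell_i$ from $A$ to $A_i$ projects to an essential simple arc that returns to the side of $\gamma$ from which it left.

These arcs are disjoint and leave from opposite sides of $\gamma$. Together with $\gamma$, they therefore span disjoint pairs of pants. Choose an admissible metric giving length $1$ to the boundaries of these pants, and apply Lemma 3.5(3).

In the new metric, $d(A,A_i)<5$. Travel from a point $o\in A_2$ to $A$, along $A$, across to $A_1$, and along $A_1$ to $ko$. Two of the four segments are shorter than $5$. The others lie on lifts of $\gamma$, which has length $1$ and is reduced by Lemma 2.1(1). By (R1), no segment contains a $j$-contact of size at least $\varepsilon L_j$, for any $j$. This contradicts Lemma 3.2. ∎

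### 3.6 Self-overlaps of a simple curve

We now show that two lifts of $\lambda$ cannot continue to fellow-travel after a bead.

*Proof of (R4).* We use induction on the length of $p$. Take the trimming and the $j$-bead $(x,y)$ from Lemma 3.4, and put $L=L_j$ and $\rho=\kappa L$. It suffices to show that
$$d_j(x_\pm,p'_\pm)\leq100\delta'_\pm+1000\rho.$$
Suppose that this fails, say for the sign $+$. Then $d_j(x_+,y_+)\leq\rho$.

*The crossing inside the bead.* Let $\hat p,\hat q$ be the oriented lines containing $p,q$. By Lemma 3.3, after translating $q$ by $K_j$, the contacts $x,y$ have the same axis $A$. It covers a curve $\gamma\in\mathcal T_j\setminus\mathcal T_{j-1}$. Translating $q$ along $A$ by a multiple of $n$ periods, we arrange that $d_{j-1}(x_+,y_+)\leq0.51L$. Then $d_{j-1}(x_+,y_+)\leq\rho$, by (3.6).

The runs along $A$ have at most $0.6n$ periods, and $\bar x,\bar y$ have at least $0.36n$. So $\hat p,\hat q$ cross $A$ at points $a\in\bar x$, $b\in\bar y$. They run along $A$ in opposite directions, with twists of the same sign. Hence they cross $A$ in opposite directions. By Lemma 2.1(2), the run at every crossing of $\lambda$ with $\gamma$ extends $0.17n$ periods on each side.

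Call a point of $\hat p$ *near* if it comes after $x_+$ and is within $0.02L$ of it for $d_j$. Define near points of $\hat q$ likewise, using $y_+$. For near points $z\in\hat p$ and $z'\in\hat q$, we claim that
$$(a,z]\text{ and }(b,z']\text{ cross no lift of }\gamma,\qquad d_{j-1}(z,z')\leq0.05L.\tag{3.8}$$

By (R2), the segment $[\bar x_+,z]$ has $d_j$-diameter at most $0.05L$. Runs along distinct lifts of $\gamma$ share at most $102$ periods. So a further crossing would put $0.16n$ periods of a run inside this segment, contrary to (3.6). By (3.6) and continuity, $d_j$ and $d_{j-1}$ agree on this segment. The same holds on $\hat q$, and (3.8) follows.

Apply (R4) for $d_j$ to the shorter pair $p^*=[x_+,p'_+]$, $q^*=[y_+,q'_+]$. By assumption, this pair is not short.

*Case 1: the pair is flat.* There are segments $J\subset p^*$ and $J'\subset q^*$ of near points, with $|J|_j=\rho$, and there is $k\in K_j$ such that $J$ and $kJ'$ fellow-travel within distance $1$. By (3.8) and (3.5), $k\in K_{j-1}$.

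By (3.8), $J$ and $kJ'$ lie in regions of different heights. So some lift $A_1$ of $\gamma$ separates them, and both lie within distance $1$ of $A_1$. Since $\rho\gg e_j$, these runs have many periods. So $\hat p$ and $k\hat q$ both cross $A_1$, in the same direction. As $J$ and $kJ'$ are on opposite sides, one line has already crossed and the other has not.

A run of many periods along $A_1$ contains no other crossing with a lift of $\gamma$. So one of $A_1$ and $A_2=k^{-1}A_1$ is $A$, and the other is the next lift crossed by the corresponding line. This contradicts Lemma 3.6 for $K_{j-1}$.

*Case 2: there is an $i$-bead, with $i\leq j$.* Let $x'\subset p^*$ and $y'\subset q^*$ be its contacts, after undoing the translation. The estimates in (R4) and our assumption give $L_i\geq\rho$. They also show that $\bar x'_-$ and $\bar y'_-$ are near.

By Lemma 3.3, the axes of these contacts satisfy $A_1=kA_2$ with $k\in K_j$. Let $\gamma'$ be the curve they cover. As before, $\hat p$ and $\hat q$ cross them at points $a'\in\bar x'$ and $b'\in\bar y'$.

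There is no crossing with a lift of $\gamma$ in $(a,a')$. By (3.8), it would lie in $\bar x'$. Two runs would then share $0.17n$ periods of one of them, contrary to (3.7). The same holds for $(b,b')$.

Suppose that $i=j$. Then $\gamma'=\gamma$ by Lemma 3.3, and $A_1,A_2$ are the next lifts crossed. Multiply $k$ by a translation of a multiple of $n$ periods along $A_1$, so that $d_{j-1}(\bar x'_-,k\bar y'_-)\leq0.51L$. Then $k\in K_{j-1}$ by (3.8) and (3.5). This again contradicts Lemma 3.6.

Suppose that $i<j$. Then $\gamma'\neq\gamma$. If these curves crossed, Lemma 2.1(3) would give a crossing of $\hat p$ with the shorter one, close to the middle of its run along the longer one. That would again violate (3.7). So $A_1$ lies in a single region, and $a'$ and $kb'$ have the same height. But the heights of $a'$ and $b'$ differ by one, a contradiction. ∎

*Proof of (R5).* Apply (R4), recalling that $\tau\geq1/24$. The pair is not short. A $j$-bead has $L_j\leq200\tau$ by (R1), so it would give $|p|_m\leq200D+200\tau$. Hence the pair is flat, and $|p'|_m>24\tau+100$. By (R3), $p'$ is longer than $2|\lambda|+100$. Lemma 2.1(1) now shows that the two lifts coincide. ∎

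This completes the induction, and the proof of Proposition 3.1.

## 4 First properties of $\Gamma(n)$

Let $\beta_1$ be any curve, and choose an admissible metric in which it has length $1$. As long as some curve lies outside $\mathcal T_m$, let $\beta_{m+1}$ be an $m$-reduced curve minimising $\tau_m$ among all such curves. By Lemma 3.5, this is possible and the sequence is graded.

Moreover, $\bigcup_mK_m=K(n)$. Otherwise the sequence would be infinite and the $r_j$ bounded. Each $\beta_j$ would then be conjugate modulo $K_{j-1}$ to one of finitely many elements of $\Gamma$, by (R3). So some $\beta_j$ would be conjugate modulo $K_{j-1}$ to an earlier term, which is impossible.

We identify $\Gamma$ with the point-pushing subgroup of $\mathrm{MCG}^\pm(S_*)$. For a simple loop $\gamma\in\Gamma$, let $\sigma(\gamma)$ be the set of boundary curves of its annular neighbourhood that are non-peripheral in $S_*$. Then $\gamma=T_aT_b^{-1}$ if $\sigma(\gamma)=\{a,b\}$, and $\gamma=T_a^{\pm1}$ if $\gamma$ is peripheral and $\sigma(\gamma)=\{a\}$ [FM, Fact 4.7]. In particular, $K(n)\subset \mathrm{DT}^n(S_*)$.

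*Proof of Theorem 1.3.* For $0<t\leq n/2$, the element $\beta_j^t$ is not in $K_{j-1}$ and moves a point by at most $0.51L_j$ for $d_{j-1}$. By (3.5), $\beta_j$ therefore has order exactly $n$ in $\Gamma(n)$.

Form $X$ from $\tilde S/K(n)$ by attaching a disc along each closed geodesic that is the image of a $j$-line, for every $j$. Then $X$ is simply connected. The group $\Gamma(n)$ acts freely away from the centres of the discs, and the stabilisers of the centres are the conjugates of the groups $\langle\beta_j\rangle$.

By the Hurewicz theorem and transversality, each class in $H_2(X)$ is represented by a diagram for $1$, with its cells capped off. The move (3.2) preserves this class, because the two diagrams inserted for $k$ have the same image in $X$ and opposite orientations. By Lemma 3.2(1), the class is represented by a sphere in $\tilde S/K(n)$, so it vanishes. Hence $X$ is contractible.

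We now use the standard argument for torsion in groups with aspherical presentations. By Smith theory [Br, VII.10], an element of prime order acting on a finite-dimensional contractible complex has a non-empty connected fixed set. So each such element fixes exactly one centre. Each non-trivial element of finite order commutes with a power of itself of prime order, so it too fixes exactly one centre. In particular, the stabilisers are malnormal.

Let $F\neq1$ be a finite subgroup. The $F$-conjugates of a non-trivial stabiliser $F_v$ contain $|F|-|F|/|F_v|\geq|F|/2$ non-trivial elements. So there is only one such conjugacy class, and $F=F_v$. Since $\beta_1$ was arbitrary, this proves (1) and (2).

A central element lies in every non-trivial malnormal subgroup. There are at least two centres, because $\Gamma(n)$ is generated by their stabilisers and its abelianisation $H_1(S;\mathbb Z/n)$ is not cyclic. So the centre of $\Gamma(n)$ is trivial.

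The forgetful map takes $\mathrm{DT}^n(S_*)$ onto $\mathrm{DT}^n(S)$. The Birman exact sequence [FM, Theorem 4.6] therefore descends to the sequence in (3), which is exact except perhaps on the left. It is exact there too, since composing with the map to $\operatorname{Aut}(\Gamma(n))$ gives the action by conjugation. ∎

*Proof of Theorem 1.4.* Take $\beta_1=x$, of length $1$. Neither the hypothesis nor the conclusion changes if we apply $T_\eta^{\pm n}$ to $y$, with $\eta$ not crossing $x$. So assume that no such move shortens $y$.

Suppose that a lift of $y$ has a run of more than $0.6n$ periods along a lift of another curve $\eta$. By Lemma 2.1(4), $\eta$ crosses $x$, and (A1) gives the conclusion.

Otherwise, let $j$ be least with $y^n\in K_j$. Then $y$ is $(j-1)$-reduced. Apply Lemmas 3.2 and 3.3 to a segment of $n$ periods on a lift of $y$. We get a run of at least $0.98n$ periods along a lift of a curve, and that curve must be $y$. Thus $y$ is conjugate to $\beta_j^{\pm1}$ modulo $K_{j-1}$. Since $y$ fixes only one centre of $X$, we have $j=1$. So $y=x$, a contradiction. ∎

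## 5 Kernels

**Proposition 5.1.** *Suppose that $\psi\in \mathrm{MCG}^\pm(S)$ is trivial in $\operatorname{Out}(\Gamma(n))$ and fixes each curve of a multicurve $M$, possibly empty. Then $\psi$ is a product of twists $T_\eta^{\pm n}$ about curves $\eta$ that do not cross $M$.*

*Proof.* Extend $M$ to a pants decomposition, whose curves are given length $1$. For each non-peripheral pants curve, add a curve of length at most $20$ that crosses it and no other pants curve. Call the resulting collection $\mu$. Multiply $\psi$ on the left by twists of the allowed kind, so as to minimise the total length of $\psi\mu$.

Suppose that $\psi x\neq x$ for some $x\in\mu$. Theorem 1.4 gives $\eta$ with $\angle_\eta(x,\psi x)\geq0.59n$. By (A1), both $\mu$ and $\psi\mu$ have projections of diameter at most $\theta$ to every annulus. So $\eta$ does not cross $M$. Moreover, all the curves of $\psi\mu$ crossing $\eta$ have twists of the same sign and of absolute value at least $0.58n$. Lemma 2.1(4) then contradicts minimality.

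So $\psi$ fixes every curve of $\mu$, and therefore has finite order. It acts trivially on $H_1(S;\mathbb Z/n)$. By Serre's lemma, a finite-order mapping class with this property is trivial when $n\geq3$ [FM, §6.4]. ∎

**Corollary 5.2.** *Both maps in Theorem 1.1 are injective.*

*Proof.* For the second map, take $M=\emptyset$. The first then follows from Theorem 1.3(3) and the five lemma. ∎

**Corollary 5.3.** *Let $Y$ be a component of $S$ cut along a non-peripheral curve, with $*$ in its interior, and let $H=\pi_1(Y,*)$. Then the map $H(n)\to\Gamma(n)$ is injective.*

*Proof.* Let $a$ be the cutting curve, viewed in $S_*$. An element $w\in H\cap K(n)$ lies in $\mathrm{DT}^n(S_*)$ and fixes $a$. By Proposition 5.1 for $S_*$, it is a product of $n$th powers of twists about curves not crossing $a$. Each of these preserves $H$ and acts trivially on $H(n)$. So $w$ is central in $H(n)$, hence trivial there. ∎

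## 6 Lifting isomorphisms

### 6.1 Elements of infinite order

The next lemma combines the usual local-to-global consequence of Behrstock's inequality with the bending of paths used in [DHS].

**Lemma 6.1.** *Let $a_0,\dots,a_l$ be curves, with $l\geq1$, such that consecutive ones cross. Suppose that, for all $i$ and $\eta$,*
$$\angle_{a_i}(a_{i-1},a_{i+1})\geq0.01n,\qquad \angle_\eta(a_i,a_{i+1})\leq0.52n,\qquad\angle_\eta(a_{i-1},a_{i+1})\leq0.52n.$$
*Then $a_l\notin \mathrm{DT}^n(S)a_0$.*

*Proof.* By induction on $j-i$, using (A1) and (A2), the curves pairwise cross and $\angle_{a_j}(a_i,a_{j-1})\leq\theta$ for $i<j$. The symmetric bound holds too. Thus $a_l\neq a_0$, and $\angle_{a_j}(a_0,a_l)>2\theta$ for $0<j<l$.

Suppose that $a_l\in \mathrm{DT}^n(S)a_0$. Give $a_0$ length $1$, and choose a counterexample starting at $a_0$ with $a_l$ shortest. Theorem 1.4 gives $\eta$ with $\angle_\eta(a_0,a_l)\geq0.59n$.

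Suppose that $\eta$ crosses neither $a_j$ nor $a_{j+1}$, for some $j$. Apply $T_\eta^{\pm n}$ to $a_j,\dots,a_l$. Each consecutive triple is unchanged up to homeomorphism, and for one sign $a_l$ gets shorter. This contradicts our choice.

So $\eta$ crosses at least one of any two consecutive curves. By (A2), each $a_j$ crossing $\eta$ satisfies $\angle_\eta(a_0,a_j)\leq\theta$ or $\angle_\eta(a_j,a_l)\leq\theta$. The first alternative gives way to the second between two indices at most $2$ apart. Hence $\angle_\eta(a_0,a_l)\leq0.52n+2\theta$, a contradiction. ∎

Fix a simple loop $\gamma\in\Gamma$, and write $\sigma=\sigma(\gamma)$. If $\gamma$ is non-peripheral, the curves of $S_*$ that become isotopic to $\gamma$ in $S$ correspond $\Gamma$-equivariantly to the vertices of the Bass–Serre tree dual to $\gamma$. Two distinct such curves are disjoint exactly when the vertices are adjacent [KLS, §7]. The set $\sigma$ spans the edge with stabiliser $\langle\gamma\rangle$. If $\gamma$ is peripheral, the single curve of $\sigma$ has stabiliser $\langle\gamma\rangle$ in $\Gamma$ and crosses all its other $\Gamma$-translates.

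By Theorem 1.3(3), $\Gamma(n)$ is a subgroup of $\mathrm{MCG}^\pm(S_*)/\mathrm{DT}^n(S_*)$. Each $g\in\Gamma(n)$ has a representative $\tilde g\in \mathrm{MCG}^\pm(S_*)$ with
$$\angle_\eta(c,\tilde gc')\leq0.51n\qquad\text{for all }\eta\text{ and all }c,c'\in\sigma.\tag{6.1}$$
To find one, give the curves of $\sigma$ length $1$, minimise the length of $\tilde g\sigma$, and use Lemma 2.1(4). We fix such a representative for each $g$, taking it in $\Gamma$ whenever possible.

**Lemma 6.2.** *If $\tilde ga$ does not cross $a$ for some $a\in\sigma$, then $\tilde g\in\Gamma$.*

*Proof.* Let $\psi\in \mathrm{DT}^n(S)$ be the image of $\tilde g$. Then $\psi\gamma$ does not cross $\gamma$, so $\psi\gamma=\gamma$ by Theorem 1.4 and (A1). By Proposition 5.1, $\psi$ is a product of $n$th powers of twists about curves not crossing $\gamma$. Realise these curves outside a neighbourhood of the loop $\gamma$. This lifts $\psi$ to an element $h\in \mathrm{DT}^n(S_*)$ fixing each curve of $\sigma$. Then $h^{-1}\tilde g\in\Gamma$ represents $g$ and satisfies (6.1). ∎

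**Lemma 6.3.** *Let $s\in\{1,2\}$, let $g_1,\dots,g_s\in\Gamma(n)$, and let $\epsilon_i=\pm1$. Suppose that $\prod_i\gamma^{\epsilon_ik}g_i$ has finite order for every $k$. Then, for each $a\in\sigma$, some $\tilde g_ia$ does not cross $a$.*

*Proof.* Suppose that every $\tilde g_ia$ crosses $a$. With indices modulo $s$, put $x_i=\tilde g_{i-1}^{-1}a$ and $y_i=\tilde g_ia$.

Give $x_i$ length $1$. Among products $h_i$ of $n$th powers of twists about curves not crossing $\sigma$, choose one minimising the length of $h_iy_i$. Then $\angle_\eta(x_i,h_iy_i)\leq0.51n$ for all $\eta$ not crossing $\sigma$.

There are at most four pairs $(i,c)$ with $c\in\sigma$ crossing both $x_i$ and $y_i$. For each, (A3) shows that the twist about $c$ of $\gamma^{\epsilon_ik}h_iy_i$ relative to $x_i$ is $\pm k$ plus a constant, up to $2\theta$. Choose $k$ so that all these numbers are at least $0.02n$ from $n\mathbb Z$. Multiplying $\gamma^{\epsilon_ik}h_i$ by $n$th powers of twists about curves of $\sigma$, we obtain $t_i$ with
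$$0.01n\leq\angle_c(x_i,t_iy_i)\leq0.51n$$
for each such pair.

We claim that $\angle_\eta(x_i,t_iy_i)\leq0.52n$ for every $\eta$. If $\eta$ does not cross $\sigma$, this follows from the construction and (A3). Suppose that $\eta$ crosses $c\in\sigma$. By (6.1), both $\angle_\eta(x_i,c)$ and $\angle_\eta(c,t_iy_i)$ are at most $0.51n$. One of them is at most $\theta$: use (A2) if $c$ crosses both $x_i$ and $t_iy_i$, and (A1) otherwise. This proves the claim.

Put $w=t_1\tilde g_1\cdots t_s\tilde g_s$ and $a_l=t_1\tilde g_1\cdots t_l\tilde g_l\,a$. Every consecutive triple of the sequence $(a_l)$ is a translate of some $(x_i,a,t_iy_i)$. By Lemma 6.1 for $S_*$, no positive power of $w$ lies in $\mathrm{DT}^n(S_*)$. But $w$ represents $\prod_i\gamma^{\epsilon_ik}g_i$, which has finite order. ∎

**Proposition 6.4.** *Let $g,h\in\Gamma(n)\setminus\langle\gamma\rangle$.*

1. *If $\gamma^kg$ has finite order for every $k$, then $\gamma$ is non-separating, $\tilde g\in\Gamma$, and $\tilde g$ takes one curve of $\sigma$ to the other.*
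2. *If $\gamma$ is separating or peripheral, and $\gamma^kg\gamma^{-k}h$ has finite order for every $k$, then $\gamma$ is non-peripheral and $\tilde g,\tilde h\in\Gamma$. Each fixes exactly one curve of $\sigma$, and they fix different curves.*

*Proof.* An element of $\Gamma\setminus\langle\gamma\rangle$ cannot preserve $\sigma$. If $\gamma$ is separating or peripheral, a $\Gamma$-translate of $a\in\sigma$ that does not cross $a$ equals $a$. With Lemmas 6.2 and 6.3, this proves (2) and shows that $\gamma$ is non-separating in (1). In that case, $\tilde g$ moves both endpoints of an edge by at most one, without preserving the edge. So it takes one endpoint to the other. ∎

**Remark 6.5.** For the one-holed torus, with $\Gamma=\langle a,b\rangle$, item (1) shows that some $b^ka^p$ has infinite order unless $p\equiv0,\pm1\pmod n$. For other $p$, the map $a\mapsto a^p$, $b\mapsto b$ therefore does not descend to the quotient of $\Gamma$ by $n$th powers of primitive elements. This contradicts the example in [CSW, §1.3], which plays no role in the proofs there.

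### 6.2 Cutting along curves

*Proof of Theorem 1.2.* Let $\varphi\colon\Gamma(n)\to\Gamma'(n)$ be an isomorphism. We use induction on $|\chi(S)|$, and write $\bar H$ for the image of a subgroup $H$ in a power quotient.

By Theorem 1.3(1), for each simple loop $c\in\Gamma$ there is a simple loop $\gamma\in\Gamma'$ with $\varphi\langle c\rangle=\langle\gamma\rangle$. If $c$ is non-separating, there is a simple loop $t$ crossing it once, and all the $c^kt$ are simple. By Proposition 6.4(1), applied to $\varphi$ and $\varphi^{-1}$, the loop $c$ is non-separating if and only if $\gamma$ is.

*Case 1: some $c$ is separating and non-peripheral.* Write $\Gamma=H_1*_{\langle c\rangle}H_2$, with $H_i=\pi_1(Y_i)$. Fix a short arc of $c$ containing $*$. Let $U_i\subset H_i$ consist of the loops formed from this arc and an essential embedded arc of $Y_i$ with the same endpoints. We orient the arcs in $Y_1$ and $Y_2$ in opposite ways.

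Then $U_i$ and $c$ generate $H_i$. For $u_i\in U_i$, the element $u_1u_2$ is simple, and so are its Dehn twists $c^ku_1c^{-k}u_2$. The loop $u_1$ is simple, and is disjoint from and not isotopic to any curve in $Y_2$. So Theorem 1.4, Corollary 5.3 and Theorem 1.3(1) for $Y_2$ give $u_1\notin\bar H_2$. Likewise $u_2\notin\bar H_1$.

Apply Proposition 6.4(2) to all pairs $(\varphi u_1,\varphi u_2)$. It shows that $\gamma$ is non-peripheral, with splitting $\Gamma'=H_1'*_{\langle\gamma\rangle}H_2'$. Fixing one of $u_1,u_2$ and varying the other, we get $\varphi\bar H_i\subset\bar H_i'$ for a suitable numbering. The same argument applies to $\varphi^{-1}$. Neither of $\bar H_1,\bar H_2$ contains the other, so $\varphi\bar H_i=\bar H'_i$.

By Corollary 5.3 and induction, $\varphi|_{\bar H_i}$ lifts to an isomorphism $\varphi_i\colon H_i\to H_i'$ induced by a homeomorphism. The peripheral element $\varphi_i(c)$ generates $\langle\gamma\rangle$ in $H_i'(n)$. By Theorem 1.4, it is conjugate to $\gamma^{\pm1}$ in $H_i'$. By malnormality, the conjugator can be chosen trivial in $H_i'(n)$.

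So we may assume that $\varphi_i(c)=\gamma^{\pm1}$. The two signs agree because $n>2$. Hence $\varphi_1$ and $\varphi_2$ define an isomorphism $\Gamma\to\Gamma'$ that lifts $\varphi$ and preserves the peripheral structure. By the classical Dehn–Nielsen–Baer theorem, it is induced by a homeomorphism.

If Case 1 does not apply to $S$, it does not apply to $S'$ either. The two surfaces are then both pairs of pants or both one-holed tori.

*Case 2: pairs of pants.* Both groups are the cocompact $(n,n,n)$ triangle group. Every isomorphism between cocompact Fuchsian groups is induced by an equivariant homeomorphism of $\mathbb H^2$ [Ma]. Passing to the quotient and removing neighbourhoods of the cone points gives the required homeomorphism.

*Case 3: one-holed tori.* Let $(c,t)$ be a basis of $\Gamma$. The endpoints of the edge $\sigma(c)$ have stabilisers $H=\langle c,tct^{-1}\rangle$ and $t^{-1}Ht$. By Proposition 6.4(1), $\varphi\bar H\subset\bar H'$, where $H'$ is the stabiliser of an endpoint of $\sigma(\gamma)$.

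By symmetry, $\varphi^{-1}\bar H'$ lies in $\bar H$ or in $t^{-1}\bar Ht$. In the second case $\bar H\subset t^{-1}\bar Ht$, and equality holds since $t$ has finite order. Either way, $\varphi\bar H=\bar H'$.

By Corollary 5.3 and Case 2, $\varphi|_{\bar H}$ is induced by a homeomorphism between the pants obtained by cutting along $c$ and $\gamma$. By Theorem 1.4, it sends the two copies of $c$ to the two copies of $\gamma$. So it extends to a homeomorphism $f\colon S\to S'$.

The element $f_*(t)^{-1}\varphi(t)$ centralises $\varphi(c)$. By malnormality, it equals $\varphi(c)^k$ for some $k$. Precomposing $f$ with the twist $t\mapsto tc^k$ gives a homeomorphism inducing $\varphi$. ∎

*Proof of Theorem 1.1.* Corollary 5.2 gives injectivity, and Theorem 1.2 with $S'=S$ gives surjectivity. ∎
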